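\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Regularization of the Schr\"odinger equation]{Regularization by noise and by random data for the Schr\"odinger equation with a distributional nonlinearity}
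\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on the circle with nonlinearity $\nabla V(u)$, where $V$ is only bounded and $\beta$-H\"older continuous, and with initial data of Gibbs type. Under an additive thermal noise we prove global strong existence, pathwise uniqueness, stability in $V$ and invariance of the Gibbs measure for every $\beta>0$. The nonlinearity may thus be a distribution of any regularity above $-1$. For $\beta>2/3$ the same conclusions hold for the deterministic Hamiltonian equation. Uniqueness holds among solutions whose one-time laws have bounded density with respect to the Gibbs measure. The proof combines random matrix estimates for the linearized equation with Young integration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A differential equation with an irregular vector field may become well posed once it is perturbed randomly. The model case of this \emph{regularization by noise} is
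\[
\mathrm dx_t=b(x_t)\dd t+\mathrm dz_t,
\]
which for Brownian $z$ has a unique strong solution whenever $b$ is bounded and measurable \cite{Zv,Ve}. Catellier and Gubinelli \cite{CG} traced the effect to the oscillations of $z$ and, for rougher noises, reached distributional $b$. Their method has two steps: a probabilistic estimate for the average of $b$ along the noise, and a deterministic theory of Young equations driven by this average.

Among partial differential equations, the parabolic ones are best understood. The stochastic heat equation is strongly well posed for bounded drifts \cite{GP}, and for distributional drifts of regularity above $-1$ \cite{ABLM}. Bechtold, Harang and Rana \cite{BHR} carried the method of \cite{CG} to the plane. They solved the one-dimensional wave equation with a distributional nonlinearity and very rough data on the characteristics. For wave equations with additive noise, strong well-posedness for H\"older drifts is proved in \cite{MP,BGS}. In all these equations the Duhamel operator gains derivatives. Two further questions are raised in \cite{BHR}. One is whether the phenomenon extends to more general operators. The other is whether it can be joined with the theory of random initial data developed by Bourgain and by Burq and Tzvetkov.

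We address both questions for the Schr\"odinger equation on the circle $\TT$, where the Duhamel operator gains no derivatives. Let $A=1-\partial_x^2$, identify $\CC$ with $\RR^2$, and let $V:\CC\to\RR$ be bounded. Consider the Hamiltonian equation
\begin{equation}\label{eq:nls}
i\partial_tu=Au+\nabla V(u),
\end{equation}
and its coupling to a heat bath of strength $\gamma\ge0$,
\begin{equation}\label{eq:snls}
\mathrm du=-(i+\gamma A^{-1})\big(Au+\nabla V(u)\big)\dd t+\sqrt{2\gamma}\,A^{-1/2}\dd W.
\end{equation}
Here $W$ is a cylindrical Wiener process on $H=L^2(\TT;\CC)$. Models of this form are studied in \cite{CFL}. The linear damping is $-\gamma u$, so it provides no smoothing either. Let $\mu$ be the Gaussian measure with covariance $A^{-1}$, whose samples are locally Brownian. The Gibbs measure is
\[
\nu_V(\mathrm d\phi)\propto\exp\Big(-\int_\TT V(\phi(x))\dd x\Big)\mu(\mathrm d\phi).
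\]

If $V$ is merely H\"older continuous, then $\nabla V$ is a distribution. Nevertheless $\nabla V(\phi)$ has a canonical meaning for $\mu$-almost every $\phi$. We call a solution \emph{dominated} if $\Law(u_t)\le C\mu$, locally uniformly in $t$; see Definition \ref{def:sol}. This is the bounded compression condition from the theory of almost everywhere flows \cite{DL,AF}. We write $C^\beta$ for the bounded $\beta$-H\"older functions. The first main result covers all H\"older exponents.

\begin{thm}\label{thm:noise}
Let $\gamma>0$, $\beta>0$ and $V\in C^\beta(\CC;\RR)$. Let $u_0$ be independent of $W$, with $\Law(u_0)\le C\mu$ for some $C$.
\begin{enumerate}
\item Equation \eqref{eq:snls} has a global dominated solution $u$, adapted to the completed filtration generated by $u_0$ and $W$. Every dominated solution with the same initial value and noise equals $u$ almost surely.
\item If $u_0$ has law $\nu_V$, then so does $u_t$ for every $t\ge0$.
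\item If $V^n\to V$ uniformly and $\sup_n\|V^n\|_{C^\beta}<\infty$, then the corresponding solutions converge to $u$ in probability in $C([0,T];H)$, for every $T$.
\end{enumerate}
\end{thm}

The second main result needs no forcing. The randomness of the initial value is enough.

\begin{thm}\label{thm:det}
The conclusions of Theorem \ref{thm:noise} hold for $\gamma=0$ if $\beta>2/3$. In particular, \eqref{eq:nls} has a unique almost everywhere defined flow $(\Phi_t)_{t\ge0}$ preserving $\nu_V$, and this flow is the limit in measure of the flows with mollified potentials.
\end{thm}

\begin{rem}
Theorem \ref{thm:det} includes every bounded Lipschitz $V$, in which case $\nabla V(u)$ is an ordinary bounded measurable nonlinearity. Without randomness, uniqueness fails even for $V\in C^{1+a}$, for any $a\in(0,1)$. Take $V(z)=-|z|^2/2+z_1z_2|z|^{a-1}$ near the origin, where $z=z_1+iz_2$. For small real functions of $t$ alone, \eqref{eq:nls} is then Peano's equation $\dot z=z|z|^{a-1}$.
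\end{rem}

\begin{rem}
For power nonlinearities, the Gibbs measure was constructed in \cite{LRS} and its invariance was proved by Bourgain \cite{Bo}. Random data results for non-algebraic nonlinearities, such as \cite{OOP,Luo}, concern the continuously differentiable functions $|u|^au$. Almost sure existence of global solutions for Borel vector fields is obtained from the Liouville equation in \cite{AFS}. We know of no earlier uniqueness theorem for Schr\"odinger equations whose nonlinearity is a distribution in the variable $u$.
\end{rem}

The proof follows the two steps of \cite{CG}. The Young drivers are now multilinear operators on $H$, as in the work of Chouk and Gubinelli \cite{ChG}. If $g:\CC\to\CC$ oscillates at frequency $k$, then along the linear flow $g(u)$ decorrelates in time $k^{-4}$. Full square-root cancellation in time should therefore gain a factor $k^{-2}$ in operator norm. This would compensate the size $k^{2-\beta}$ of the corresponding part of $\nabla^2V$ exactly when $\beta>0$.

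Dispersion provides this cancellation on short time intervals, through a variant of Pisier's inequality for $p$-orthogonal sums \cite{Pi}; see also \cite{GPRY}. We transfer it to the nonlinear equation by restarting the linear flow at each time, which uses only one-time laws. Beyond time $k^{-2}$ the noise provides the cancellation, through the forward--backward martingale decomposition \cite{LZ}, used as in \cite{GJ}.

Section \ref{sec:not} fixes notation. Section \ref{sec:young} contains the deterministic stability estimate, and Section \ref{sec:reg} the probabilistic bounds on the drivers. The main theorems are proved in Section \ref{sec:main}. Section \ref{sec:open} lists open problems.

\section{Notation}\label{sec:not}

The circle $\TT=\RR/2\pi\ZZ$ carries its normalized measure, and $H$ is a real Hilbert space. Unmarked norms are norms in $H$ or operator norms. Put
\[
\jp n^2=1+n^2,\qquad S(t)=e^{-itA},\qquad e_n(t,x)=e^{i(nx-t\jp n^2)},\qquad \Gamma=i+\gamma A^{-1}.
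\]
The measure $\mu$ is the law of $\phi=\sum_n\zeta_n\jp n^{-1}e^{inx}$, with independent standard Gaussian vectors $\zeta_n\in\RR^2$. The norm $\|\phi\|_{C^{2/5}}$ has moments of all orders.

The letters $k,l,K,L$ denote powers of two. Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Let $\Pi_L$ be the Fourier multiplier $\chi(n/L)$ on $\TT$, and $P_N$ the projection onto $|n|\le N$. On the target $\RR^2$ set
\[
V_{\le K}=\chi(|D|/K)V=\sum_{k\le K}V_k,\qquad b_k=\nabla V_k,\qquad b_{\le K}=\nabla V_{\le K}.
\]
A \emph{$k$-block} is a function on $\RR^2$, bounded by $1$, with spectrum in $\{k/2\le|\cdot|\le2k\}$, or in $\{|\cdot|\le2\}$ if $k=1$. By Bernstein's inequality, $\nabla^mb_k$ is $O(k^{m+1-\beta})$ times a $k$-block.

Throughout, $\gamma$ and $\beta$ are as in one of the two main theorems, and we may assume $\beta<1$. Set
\begin{equation}\label{eq:par}
\rho=\begin{cases}2,&\gamma>0,\\1+\beta/2,&\gamma=0,\end{cases}\qquad
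\sigma=\rho-2+\beta\in(0,\beta],\qquad\eta=\frac\sigma{40},\qquad\theta=\frac12+\eta.
\end{equation}
We work on the time interval $[0,1]$; any bounded interval is treated in the same way. Implicit constants may depend on $\beta$, $\gamma$, upper bounds for $\|V\|_{C^\beta}$ and for the domination constant, and moment exponents.

For a random variable $F$ in a normed space, $F\prec c$ means that $\|F\|_{L^p}\le C_{p,\eps}k^\eps c$ for all $p<\infty$ and $\eps>0$, uniformly in the other parameters present. Functions of $\phi$ are measured under $\mu$. A quantity is \emph{negligible} if it is $O(k^{-m})$ for every $m$.

We use three standard facts. First, let $g$ be bounded with spectrum in $\{k/4\le|\cdot|\le4k\}$, and let $\zeta$ be a standard Gaussian vector in $\RR^2$. Then \cite[Lemma 2.4]{BCD}
\begin{equation}\label{eq:heat}
\sup_z|\EE g(z+r\zeta)|\lesssim e^{-ck^2r^2}\|g\|_\infty.
\end{equation}

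Second, for intervals with $|I|\le1$,
\begin{equation}\label{eq:mv}
\int_I\Big|\sum_mc_me^{-irm^2}\Big|^2\dd r\lesssim\sum_m|c_m|^2\big(|I|+\min(|I|^{1/2},\jp m^{-1})\big).
\end{equation}
To see this, majorize $1_I$ by a nonnegative function with spectrum in $[-|I|^{-1},|I|^{-1}]$, and count the $m'$ with $|m'^2-m^2|\le|I|^{-1}$. Applying \eqref{eq:mv} with $m=n-n'$ for fixed $n+n'$ gives the localized form of Zygmund's inequality \cite{Zy},
\begin{equation}\label{eq:str}
\Big\|\sum_{n,n'}c_{nn'}e_ne_{n'}\Big\|_{L^2(I\times\TT)}\lesssim|I|^{1/4}\|c\|_{\ell^2},\qquad
\|S(\cdot)w\|_{L^4(I\times\TT)}\lesssim|I|^{1/8}\|w\|.
\end{equation}

Third, if $V\in C_b^\infty$, the nonlinearity is Lipschitz on $H$, so \eqref{eq:snls} is globally well posed. The measure $\nu_V$ is invariant, and the time reversal of the stationary solution is the stationary solution with $i$ replaced by $-i$. Both properties are elementary for the Galerkin nonlinearity $P_N\nabla V(P_Nu)$, and they pass to the limit by Gronwall's lemma. Since $\nu_V$ and $\mu$ are comparable, $\Law(u_0)\le C\mu$ implies that the law of the path $u$ is at most a constant times the stationary law. In particular $\Law(u_t)\le Ce^{4\|V\|_\infty}\mu$.

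\section{Young integrals and stability of the equation}\label{sec:young}

Let $m\in\{0,1,2\}$, and let $a_r(x)$ be a bounded field of real $m$-linear maps on $\RR^2$ with values in $\RR^2$. Define the \emph{averaged operators}
\[
X^m_{s,t}[a](w_1,\dots,w_m)=\int_s^tS(-r)\,a_r\big(S(r)w_1,\dots,S(r)w_m\big)\dd r.
\]
Thus $X^0_{s,t}[a]\in H$. We write $X^{2,N}$ for $X^2$ with $P_N$ applied to both inputs and to the output, and we put $[X]_{\theta;J}=\sup_{s<t\in J}\|X_{s,t}\|/|t-s|^\theta$. Duality, H\"older's inequality and \eqref{eq:str} give
\begin{equation}\label{eq:triv}
\|X^1_{s,t}[a]\|\lesssim|t-s|^{7/8}\|a\|_{L^\infty_tL^4_x},\qquad
\|X^2_{s,t}[a]\|\lesssim|t-s|^{3/4}\|a\|_{L^\infty_{t,x}}.
\end{equation}

The next estimate is pathwise. Its point is that $\Lambda$ does not depend on $K$.

\begin{prop}[Stability]\label{prop:stab}
Let $y,y'$ solve \eqref{eq:snls} on $J=[t_0,1]$, with potential $V_{\le K}$ and the same noise. Put $N=K^{150}$. Assume that $y$ and $y'$ have norm at most $K$ in $L^4(J;C^{2/5})$, and that
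\[
\big[X^1[\nabla b_{\le K}(y)]\big]_{\theta;J}\le Z,\qquad
\big[X^{2,N}[\nabla^2b_{\le K}(y)]\big]_{\theta;J}\le K^2.
\]
There is $\Lambda=\Lambda(Z)$ with the following property. If $\|y_{t_0}-y'_{t_0}\|\le\delta$ and $K^{-3}\le\delta\le K^{-2}/\Lambda$, then $\sup_J\|y-y'\|\le\Lambda\delta$.
\end{prop}

\begin{proof}
Write $b=b_{\le K}$, $v_t=S(-t)(y'_t-y_t)$, $w=P_Nv$ and $(Sw)_t=S(t)w_t$. Then
\[
\dot v=-\gamma v-\Gamma S(-t)\big(b(y')-b(y)\big),\qquad b(y')-b(y)=P_N\big(b(y+Sw)-b(y)\big)+e,
\]
where the second identity defines $e$. We have $\|b\|_{C^1}\lesssim K^2$ and $\|(1-P_N)f\|\lesssim N^{-1/3}\|f\|_{C^{2/5}}$. Hence $\|e\|_{L^4(J;H)}\lesssim K^{-47}\le\delta$. It follows that $\sup_J\|v-w\|\lesssim\delta$, and it remains to bound $w$.

For $I=[s,s']\subset J$ put $\|w\|_I=\sup_I\|w\|+|I|^\theta[w]_{\theta;I}$. For every interval $I'\subset I$,
\[
\|Sw\|_{L^4(I'\times\TT)}\lesssim|I'|^{1/8}\|w\|_I.
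\]
Indeed, approximate $w$ by step functions on the dyadic partitions of $I'$. By \eqref{eq:str}, the difference between levels $j$ and $j+1$ contributes $O(2^{j/8-j\theta}|I'|^{1/8}\|w\|_I)$. Interpolating with $L^2$, we obtain for $q=4-4\eta$
\begin{equation}\label{eq:Lq}
\|Sw\|^q_{L^q(I'\times\TT)}\lesssim|I'|^\theta\|w\|_I^q.
\end{equation}

Taylor's formula gives
\[
b(y+Sw)-b(y)=\nabla b(y)Sw+\tfrac12\nabla^2b(y)(Sw,Sw)+O\big(K^{q-\beta}|Sw|^{q-1}\big).
\]
After applying $P_NS(-t)$, the time integrals of the first two terms are Young integrals against $X^1$ and $X^{2,N}$. Young's inequality applies to them because $2\theta>1$. We test the remainder against a linear solution and use H\"older's inequality and \eqref{eq:Lq}. This yields
\[
[w]_{\theta;I}\lesssim(1+Z)\|w\|_I+K^2\|w\|_I^2+K^{q-\beta}\|w\|_I^{q-1}+\delta.
\]
If $\|w\|_I\le K^{-2}$, then $K^{q-\beta}\|w\|_I^{q-2}\le K^{4\eta-\beta}\le1$, and therefore
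\[
\|w\|_I\le\|w_s\|+C|I|^\theta\big((1+Z)\|w\|_I+\delta\big).
\]
For $|I|\le c(Z)$ this implies $\|w\|_I\le2\|w_s\|+\delta$. Since $w$ is Lipschitz in time, $\|w\|_{[s,s']}$ is continuous in $s'$. So the last bound holds as soon as its right side is less than $K^{-2}$. Iterating over $\lceil1/c(Z)\rceil$ intervals proves the claim.
\end{proof}

\section{Regularization along dominated solutions}\label{sec:reg}

We first give a meaning to the nonlinearity.

\begin{lem}\label{lem:fixed}
For every $l$-block $h$, every $f\in L^2(\TT)$ and every $p<\infty$,
\[
\Big\|\int_\TT f(y)h(\phi(y))\dd y\Big\|_{L^p(\mu)}^2\lesssim\sum_n|\hat f(n)|^2\frac{l^2}{l^4+n^2}.
\]
\end{lem}

\begin{proof}
Splitting $f$ at frequency $l^2$, we see that it suffices to prove
\[
\Big\|\int fh(\phi)\Big\|_{L^p}\lesssim l^{-1}\|f\|_2,\qquad\Big\|\int f'h(\phi)\Big\|_{L^p}\lesssim l\|f\|_2.
\]
By a partition of unity we may assume that $f$ is supported in the arc $(0,\pi)$. On this arc the law of $\phi$ is at most a constant times the law of a planar Brownian motion $\mathsf w$, of suitable speed and with a Gaussian starting point. This follows from the Feynman--Kac formula, since the complementary arc contributes a Mehler kernel bounded by $Ce^{-c|\phi(0)|^2}$.

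Let $T_y$ be the semigroup of $\mathsf w$. Then
\[
\int f(y)h(\mathsf w_y)\dd y=\int f(y)T_yh(\mathsf w_0)\dd y+\int_0^\pi\Big(\int_{y'}^\pi f(y)\nabla T_{y-y'}h(\mathsf w_{y'})\dd y\Big)\cdot\mathrm d\mathsf w_{y'}.
\]
By \eqref{eq:heat}, $|T_yh|+l^{-1}|\nabla T_yh|\lesssim e^{-cl^2y}$ for $y\le\pi$; for $l=1$ this is trivial. The first bound follows from the Burkholder--Davis--Gundy inequality and Young's convolution inequality. For the second, It\^o's formula gives
\[
\int f'h(\mathsf w)\dd y=-c_1\int f\nabla h(\mathsf w)\cdot\mathrm d\mathsf w-c_2\int f\Delta h(\mathsf w)\dd y.
\]
The stochastic integral is $O(l\|f\|_2)$ in $L^p$. So is the last term, by the first bound.
\end{proof}

In particular $\|b_l(\phi)\|_{L^p(\mu;H^{-1})}\lesssim l^{-\beta}$. We may thus define
\begin{equation}\label{eq:bdef}
\bb(\phi)=\sum_lb_l(\phi),\qquad\|\bb-b_{\le K}\|_{L^p(\mu;H^{-1})}\lesssim K^{-\beta}.
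\end{equation}
If $V$ is Lipschitz, then $\bb(\phi)=\nabla V(\phi)$ for almost every $\phi$, because $b_{\le K}\to\nabla V$ boundedly and almost everywhere.

\begin{defn}\label{def:sol}
Let $W$ be a cylindrical Wiener process on a filtered probability space. A \emph{dominated solution} is an adapted process $u$ with continuous paths in $H$ that has the following two properties. First, $\Law(u_t)\le C\mu$ with $C$ locally bounded in $t$. Second, every Fourier coefficient of \eqref{eq:snls} holds in integral form, with $\nabla V(u)$ interpreted as $\bb(u)$.
\end{defn}

The rest of this section proves the following estimate.

\begin{thm}\label{thm:avg}
Let $u$ be a dominated solution, let $g$ be a $k$-block with values in the appropriate space of multilinear maps, and let $k^{150}\le N\le k^{300}$. Let $Y$ be any of
\[
X^0[g(u)],\qquad X^1[g(u)],\qquad k^{-1}X^{2,N}[g(u)].
\]
Then
\begin{equation}\label{eq:avg1}
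Y_{s,t}\prec k^{-2}|t-s|^{1/2}+k^{-1}|t-s|.
\end{equation}
If $V\in C_b^\infty$, then moreover
\begin{equation}\label{eq:avg2}
Y_{s,t}\prec k^{-\rho}|t-s|^{1/2},
\end{equation}
with constants that depend on $V$ only through $\|V\|_{C^\beta}$.
\end{thm}

We may assume that $k$ is large and that $|t-s|\ge k^{-4}$. Otherwise the claims follow from \eqref{eq:triv} and the bound $O(|t-s|)$ for $X^0$ and $X^1$.

\subsection{Reduction to matrices}

Write $z^+=z$ and $z^-=\bar z$. For a scalar function $a$ on $\TT$, let $B_r(a)$ be one of the matrices
\[
\Big(\int ae_n\Big)_n,\qquad\Big(\int ae_n^\pm e_{n'}\Big)_{n,\,n'},\qquad
k^{-1}\Big(\int ae_n^\pm e_{n'}e_{n''}\Big)_{n,\,(n',n'')}.
\]
The integrals are over $\TT$ at time $r$, and all indices lie in $[-N,N]$. We have $B_{t+r}(a)=\cU_tB_r(a)$, where $\cU_t$ multiplies on both sides by diagonal unitary matrices. For $2\le q\le\infty$,
\begin{equation}\label{eq:B}
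\Big\|\int_IB_r(a_r)\dd r\Big\|\lesssim(|I|^{1/2}+k^{-2})N^{1/q}\|a\|_{L^2(I;L^q)}.
\end{equation}
Indeed, test the matrix against unit vectors and apply the Cauchy--Schwarz inequality on $I\times\TT$. By Bernstein's inequality, $a\sum_nc_ne_n^\pm$ has $L^2$ norm $O(N^{1/q}\|a\|_{L^2L^q})$. The other factor has norm $|I|^{1/2}$ in the first two cases. In the third case \eqref{eq:str} bounds it by a multiple of $k^{-1}|I|^{1/4}\le|I|^{1/2}+k^{-2}$.

\begin{lem}\label{lem:red}
It suffices to prove \eqref{eq:avg1} and \eqref{eq:avg2} for $\int_s^tB_r(g(\Pi_Lu_r))\dd r$, where $L=k^{10}$ and $g$ is a complex-valued $k$-block.
\end{lem}

\begin{proof}
Each pairing $\langle X^m[g(u)](w_1,\dots,w_m),w_0\rangle$ is a sum of boundedly many terms
\[
c\operatorname{Re}\iint\tilde g(u)\prod_{j=0}^m(Sw_j)^\pm,
\]
with scalar $k$-blocks $\tilde g$. Among three signs, two agree. After conjugating and reordering, each term is therefore controlled by one of the matrices above, taken with $N=\infty$ when $m\le1$.

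In $L^\infty(\TT)$, the functions $g(u_r)$, $g(\Pi_Lu_r)$ and $a_r=\Pi_Lg(\Pi_Lu_r)$ differ by $O(k^{-3}\|u_r\|_{C^{2/5}})$. By \eqref{eq:B} with $q=\infty$, they are interchangeable. This settles $m=2$. It also settles $m=0$, since $a_r$ has frequencies at most $2L$.

Let $m=1$. The equation and \eqref{eq:bdef} give $\|\hat u_t(n)-\hat u_s(n)\|_{L^p}\lesssim\jp n|t-s|^{1/2}$. Kolmogorov's theorem then gives $\|a\|_{C^{1/3}_tL^\infty_x}\prec L^3$. The entries of the infinite matrix $\int_s^tB_r(a_r)\dd r$ vanish unless $|n'\pm n|\le2L$. For the sign $-$, all diagonal entries equal the $(0,0)$ entry, so the diagonal part is bounded by the norm of the finite matrix. Every other nonzero entry with $\max(|n|,|n'|)>N$ has time frequency $|\jp{n'}^2\pm\jp n^2|\ge N$. It is therefore $O(N^{-1/3}\|a\|_{C^{1/3}L^\infty})$. By Schur's test these entries form a matrix that is $\prec L^4N^{-1/3}\le k^{-10}$.
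\end{proof}

\subsection{Cancellation along the linear flow}

The next lemma is an approximate version of a weak form of Pisier's inequality \cite{Pi}. For even $q$ and a random matrix $Y$, put $\|Y\|_{(q)}=(\EE\tr(YY^*)^{q/2})^{1/q}$. This norm has Rademacher type $2$, with a constant depending only on $q$ \cite{TJ}.

\begin{lem}\label{lem:pisier}
Let $Y_1,\dots,Y_n$ be random matrices with $|\EE\tr(Y_{j_1}Y_{j_2}^*\cdots Y_{j_{q-1}}Y_{j_q}^*)|\le\lambda^q$ whenever the indices are distinct. Then
\[
\Big\|\sum_jY_j\Big\|_{(q)}\lesssim_q\Sigma+n\lambda,\qquad\Sigma^2=\sum_j\|Y_j\|_{(q)}^2.
\]
\end{lem}

\begin{proof}
Let $Y=\sum_jY_j$. Colour the indices independently and uniformly with $q$ colours, and let $Y^{(c)}$ be $q$ times the sum over colour $c$. By symmetrization and type $2$, there is a colouring with $\|Y^{(c)}-Y\|_{(q)}\lesssim\Sigma$ for every $c$. The colour classes are disjoint, so
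\[
\big|\EE\tr\big(Y^{(1)}Y^{(2)*}\cdots Y^{(q)*}\big)\big|\le(qn\lambda)^q.
\]
Expand each factor around $Y$ and use H\"older's inequality. This gives
\[
\|Y\|_{(q)}^q\lesssim(n\lambda)^q+\sum_{j=1}^q\|Y\|_{(q)}^{q-j}\Sigma^j,
\]
and the claim follows.
\end{proof}

Put $\Psi^L_r=\Pi_LS(r)\phi$. A random field $a_r(x)$ is \emph{admissible} if it is a sum of boundedly many terms
\[
g(\Psi^L_r(x))\int_\TT\kappa(r,x,y)h(\phi(y))\dd y.
\]
In each term $g$ is a $k$-block and $L\ge k^2$. The functions $\kappa$ and $h$ are deterministic, with $|\kappa|\le k^C$ and $|h(z)|\le k^C(1+|z|)$ for a fixed $C$.

\begin{prop}\label{prop:static}
Let $T\le k^{-1}$, and let $a$ be admissible with $a_r(x)\prec\alpha(r)$. Then, up to a negligible error,
\[
\int_0^TB_r(a_r)\dd r\prec k^{-2}\|\alpha\|_{L^2(0,T)}.
\]
\end{prop}

\begin{proof}
Fix a small $\eps>0$, and take $q$ even and so large that $N^{2/q}\le k^\eps$. Cut $[0,T]$ into consecutive intervals $I_0,I_1,\dots$ of length $\delta=k^{-4+\eps}$, the last possibly shorter. Put $Y_j=\int_{I_j}B_r(a_r)\dd r$. These matrices have rank $O(N)$, so \eqref{eq:B} gives
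\[
\|Y_j\|_{(q)}\lesssim k^{-2+2\eps}\|\alpha\|_{L^2(I_j)}.
\]
This handles $Y_0$. We apply Lemma \ref{lem:pisier} separately to the remaining even and odd indices. The traces in that lemma are integrals, against kernels bounded by a power of $k$, of expressions
\begin{equation}\label{eq:corr}
\EE\prod_{j=1}^qg_j\big(\Psi^{L_j}_{r_j}(x_j)\big)h_j(\phi(y_j)),\qquad\delta\le r_j\le T,\quad|r_j-r_1|\ge\delta\ \text{ for }j\ne1.
\end{equation}
It is enough to show that \eqref{eq:corr} is negligible, uniformly in the points. To do so we find a perturbation of $\phi$ that moves the first factor and hardly affects the others.

Let $M=\lceil k^{2-\eps/4}\rceil$ and
\[
v_0=\frac1{2M+1}S(-r_1)\sum_{|n|\le M}e^{in(\cdot-x_1)}.
\]
Then $\Pi_{L_j}v_0=v_0$, $S(r_1)v_0(x_1)=1$ and $\|v_0\|_{H^1}\lesssim M^{1/2}$. For $\delta\le|r-r_1|\le T$, van der Corput's second derivative test gives
\[
\|S(r)v_0\|_\infty\lesssim|r-r_1|^{1/2}+M^{-1}|r-r_1|^{-1/2}\lesssim k^{-\eps/4}.
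\]
This applies to $r=0$ and to $r=r_2,\dots,r_q$. Now set
\[
v(y)=v_0(y)\min\big(1,M\dist(y,\{y_1,\dots,y_q\})\big).
\]
The function $v-v_0$ is supported on a set of measure $O(1/M)$. It is bounded by $\|v_0\|_\infty$, and its derivative is $O(M\|v_0\|_\infty)$. Hence
\[
\|\widehat{v-v_0}\|_{\ell^1}\lesssim\|v-v_0\|_{L^2}^{1/2}\|v-v_0\|_{H^1}^{1/2}\lesssim k^{-\eps/4}.
\]
Thus $v(y_j)=0$ for all $j$, and $\|v\|_{H^1}\lesssim M^{1/2}$. The numbers $c_j=\Pi_{L_j}S(r_j)v(x_j)$ satisfy $c_1=1+o(1)$, and $c_j=o(1)$ for $j\ne1$.

The Cameron--Martin space of $\mu$ is $H^1$. We can therefore write $\phi=\tilde\phi+zv$, where $z\in\CC$ is independent of $\tilde\phi$ and $\|v\|_{H^1}z$ is a standard Gaussian vector. The factors $h_j(\phi(y_j))$ do not depend on $z$. As a function of $z$, the product of the $g_j$ is bounded by $1$. By the bounds on the $c_j$, its spectrum lies in $\{k/4\le|\cdot|\le4k\}$ for large $k$. By \eqref{eq:heat}, its conditional expectation given $\tilde\phi$ is $O(e^{-ck^2/M})$. So \eqref{eq:corr} is negligible.
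\end{proof}

\subsection{From the linear to the nonlinear flow}\label{sec:forward}

Let $(\xi_j)$ be the real and imaginary parts of the $\zeta_n$, and let $\partial_j=\partial/\partial\xi_j$. Let $(\lambda_j)$ be the corresponding coordinates of $A^{-1}\bb$, so that $|\lambda|=\|\bb\|_{H^{-1}}\prec1$. The terms of \eqref{eq:snls} that involve $\gamma$ have generator $\gamma\cL$, where
\[
\cL=\cL_0-\sum_j\lambda_j\partial_j,\qquad\cL_0=\sum_j(\partial_j^2-\xi_j\partial_j).
\]
For a smooth matrix-valued function $F$ of finitely many coordinates, with bounded derivatives, put
\[
\cE(F)^2=\max\Big(\Big\|\sum_j\partial_jF^*\partial_jF\Big\|,\Big\|\sum_j\partial_jF\partial_jF^*\Big\|\Big).
\]
Then $\|(\cL-\cL_0)F\|\le|\lambda|\cE(F)$. Let $\mathcal M$ be the martingale part of $\cU_tF(u_t)$. For even $q$, the noncommutative Burkholder--Gundy inequality \cite{PX} bounds the $L^q$ norm of $\mathcal M_t-\mathcal M_s$ by $C_qN^{2/q}|t-s|^{1/2}\|\cE(F)\|_{L^q(\mu)}$. Hence
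\begin{equation}\label{eq:bdg}
\cE(F)\prec c\quad\Longrightarrow\quad\mathcal M_t-\mathcal M_s\prec c\,|t-s|^{1/2}.
\end{equation}

Fix $k^2\le L\le k^{10}$ and $k^{-10}\le T\le k^{-1}$. We consider two observables $a(\phi)$, each with an amplitude $\mathsf a$:
\begin{align*}
a(\phi)&=g(\Pi_L\phi),&\mathsf a&=1;\\
a(\phi)&=g(\Pi_L\phi)-g(\Pi_{L/2}\phi),&\mathsf a&=kL^{-1/2}\qquad(L\ge2k^2).
\end{align*}
In both cases $a(\phi)(x)\prec\mathsf a$. Define
\[
F(\phi)=\int_0^T\Big(1-\frac rT\Big)B_r\big(a(S(r)\phi)\big)\dd r,\qquad
\bar F(\phi)=\frac1T\int_0^TB_r\big(a(S(r)\phi)\big)\dd r.
\]
Let $G_l(\phi)=DF(\phi)[ib_l(\phi)]$, and $G=\sum_lG_l=DF[i\bb]$. An integration by parts shows that the derivative of $\cU_tF(S(t)\phi)$ at $t=0$ is $\bar F(\phi)-B_0(a(\phi))$. It\^o's formula therefore gives
\begin{equation}\label{eq:ito}
\begin{split}
\int_s^tB_r(a(u_r))\dd r={}&\cU_sF(u_s)-\cU_tF(u_t)+\mathcal M_t-\mathcal M_s\\
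&+\int_s^t\cU_r(\bar F+\gamma\cL F-G)(u_r)\dd r.
\end{split}
\end{equation}
Every term on the right can be estimated from one-time laws.

\begin{lem}\label{lem:F}
We have
\begin{gather*}
F\prec\mathsf ak^{-2}T^{1/2},\qquad\bar F\prec\mathsf ak^{-2}T^{-1/2},\qquad\cE(F)\prec k^{-1}T^{1/2},\qquad\cL F\prec T^{1/2},\\
G\prec k^{-1}T^{1/2}L^{(1-\beta)/2}.
\end{gather*}
More precisely, with $l_*=k^{200/\beta}$,
\begin{equation}\label{eq:Gl}
G_l\prec k^{-1}T^{1/2}l^{1-\beta}\min(1,L^{1/2}/l)\quad\text{for }l\le l_*,\qquad\sum_{l>l_*}G_l\prec k^{-100}.
\end{equation}
\end{lem}

\begin{proof}
The bounds on $F$ and $\bar F$ are instances of Proposition \ref{prop:static}. The derivative $DF[v]$ is formed from the fields $\nabla g(\Psi^L_r)\cdot\Pi_LS(r)v$, and the same fields with $L/2$. The proposition gives $\partial_jF\prec\jp n^{-1}k^{-1}T^{1/2}$ when $\xi_j$ belongs to mode $n$. Summing the squares bounds $\cE(F)$. Next,
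\[
\cL_0\,g(\Psi^L_r(x))=c_L\Delta g(\Psi^L_r(x))-\nabla g(\Psi^L_r(x))\cdot\Psi^L_r(x),\qquad c_L=O(1).
\]
This field is admissible, with $h(z)=z$ or $\bar z$ in the last term, and it is $\prec k^2$. This bounds $\cL_0F$, and hence $\cL F$.

By Lemma \ref{lem:fixed},
\[
\Pi_LS(r)b_l(\phi)(x)\prec l^{1-\beta}\min(1,L^{1/2}/l).
\]
For $l\le l_*$ the field defining $G_l$ is admissible, and we use Proposition \ref{prop:static}. For $l>l_*$ we use \eqref{eq:B}, which gives $G_l\prec kL^{1/2}l^{-\beta}$. This proves \eqref{eq:Gl}. The bound on $G$ follows by summation, as $0<\beta<1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:avg1}, and of \eqref{eq:avg2} for $\gamma=0$]
Write $g(\Pi_{k^{10}}\phi)$ as $g(\Pi_{k^2}\phi)$ plus $O(\log k)$ dyadic differences. Each piece has amplitude $\mathsf a=kL^{-1/2}\le1$. Apply \eqref{eq:ito} to each piece with $T=\min(T_L,|t-s|)$, where $T_L=L^{-1}$ if $\gamma>0$, and $T_L=L^{-1+\beta/2}$ if $\gamma=0$. By Lemma \ref{lem:F}, the terms with $F$, $\bar F$ and $G$ are together
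\[
\prec k^{-2}|t-s|^{1/2}+k^{-1}|t-s|\big((LT_L)^{-1/2}+T_L^{1/2}L^{(1-\beta)/2}\big).
\]
If $\gamma=0$, there are no other terms, and the bracket equals $2L^{-\beta/4}\le2k^{-\beta/2}$. This proves both estimates. If $\gamma>0$, the bracket is at most $2$, and $T\le k^{-2}$. The martingale term is then $\prec k^{-2}|t-s|^{1/2}$ by \eqref{eq:bdg}, and the term with $\cL F$ is $\prec k^{-1}|t-s|$.
\end{proof}

\subsection{The gain from the noise}

Now let $\gamma>0$ and $V\in C_b^\infty$. By Section \ref{sec:not}, we may assume that $u$ is stationary. Add It\^o's formulas for $\cU_rF(u_r)$ forward and backward in time, as in \cite{LZ,GJ}. The Hamiltonian terms and the derivatives of $\cU_r$ cancel. So $2\gamma\int_s^t\cU_r\cL F(u_r)\dd r$ is the sum of a forward and a backward martingale increment, and \eqref{eq:bdg} gives
\begin{equation}\label{eq:lz}
\cE(F)\prec c\quad\Longrightarrow\quad\int_s^t\cU_r\cL F(u_r)\dd r\prec c\,|t-s|^{1/2}.
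\end{equation}
Since $|\lambda|\prec1$, the same holds with $\cL_0$ in place of $\cL$. Let
\[
Q_\tau f(\phi)=\EE'f\big(e^{-\tau}\phi+\sqrt{1-e^{-2\tau}}\,\phi'\big)
\]
be the semigroup of $\cL_0$, where $\phi'$ is an independent copy of $\phi$.

\begin{lem}\label{lem:OU}
Let $f$ take values in matrices of the same size as $B_r$, and suppose that $f$ has moments of all orders. If $Q_\tau f\prec c(\tau)$ for $0<\tau\le1$, then
\[
\int_s^t\cU_rf(u_r)\dd r\prec|t-s|^{1/2}\int_0^1\tau^{-1/2}c(\tau)\dd\tau.
\]
\end{lem}

\begin{proof}
First let $f$ be a smooth bounded function of finitely many coordinates, with bounded derivatives. Then $f=Q_1f-\cL_0\int_0^1Q_\tau f\dd\tau$. Gaussian integration by parts gives
\[
\partial_jQ_\tau f(\phi)=(e^{2\tau}-1)^{-1/2}\,\EE'\big[\xi_j'f\big(e^{-\tau}\phi+\sqrt{1-e^{-2\tau}}\,\phi'\big)\big].
\]
Apply Bessel's inequality to $fv$ and to $f^*v$, for fixed vectors $v$. This shows that $\cE(Q_\tau f)^2\lesssim\tau^{-1}Q_\tau\|f\|^2$. By the semigroup property, $\|\cE(Q_\tau f)\|_{L^q}\lesssim\tau^{-1/2}\|Q_{\tau/2}f\|_{L^q}$ for $q\ge2$. Also $\|Q_1f\|_{L^q}\le\|Q_\tau f\|_{L^q}$. The argument for \eqref{eq:lz} thus gives, for even $q$,
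\[
\Big\|\int_s^t\cU_rf(u_r)\dd r\Big\|_{L^q}\lesssim N^{2/q}|t-s|^{1/2}\int_0^1\tau^{-1/2}\|Q_\tau f\|_{L^{2q}(\mu)}\dd\tau.
\]
Both sides are continuous in $f\in L^{2q}(\mu)$, so the inequality holds for all such $f$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:avg2} for $\gamma>0$]
By \eqref{eq:avg1} we may assume $|t-s|\ge k^{-2}$. Use \eqref{eq:ito} with $a(\phi)=g(\Pi_L\phi)$, $L=k^{10}$ and $T=k^{-2}$. By Lemma \ref{lem:F}, \eqref{eq:bdg} and \eqref{eq:lz}, the terms with $F$, $\mathcal M$, $\cL F$ and $\sum_{l>l_*}G_l$ are all $\prec k^{-2}|t-s|^{1/2}$. We estimate the remaining terms by Lemma \ref{lem:OU}. Fix a small $\eps>0$. It suffices to show that the integral $\int_0^1\tau^{-1/2}c(\tau)\dd\tau$ is $O(k^{-2+\eps})$ for $\bar F$, and $O(k^{-2+\eps}l^{-\beta})$ for $G_l$ with $l\le l_*$.

\emph{Step 1: the term $\bar F$.} As a function of the zero mode of $\phi$, $g(\Psi^L_r(x))$ is a $k$-block. By \eqref{eq:heat}, $Q_\tau\bar F$ is negligible for $\tau\ge k^{-2+\eps}$. For smaller $\tau$ we use $\bar F\prec k^{-1}$ and the contractivity of $Q_\tau$ on $L^p(\mu)$. This gives the required bound.

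\emph{Step 2: $G_l$ for $16k\le l\le l_*$.} As a function of the zero mode, $\nabla g(\Psi^L_r(x))\otimes b_l(\phi(y))$ has spectrum in $\{l/4\le|\cdot|\le4l\}$. Hence $Q_\tau G_l$ is negligible for $\tau\ge k^\eps l^{-2}$. For smaller $\tau$ we use $G_l\prec k^{-2}l^{1-\beta}$, which follows from \eqref{eq:Gl}. Again this gives the required bound.

\emph{Step 3: $G_l$ for $l<16k$.} Here the oscillations in the zero mode may cancel, so we use the other modes. Let $\mathcal K_r$ be the convolution kernel of $\Pi_LS(r)$. Put
\[
d=\min\big(\pi/2,\,k^{-2+\eps}/\tau\big),\qquad E=\{x\in\TT:\dist(x,\pi\ZZ)\le d\}.
\]
In the field $\nabla g(\Psi^L_r)\cdot(\mathcal K_r*ib_l(\phi))$, split $\mathcal K_r=1_E\mathcal K_r+1_{E^c}\mathcal K_r$. This writes $G_l=G_l'+G_l''$.

Suppose that $x-y\notin E$. We have $\Psi^L_r(x)=c\phi(y)+\Xi$ for some $c\in\CC$, where $\Xi$ is an isotropic Gaussian vector independent of $\phi(y)$. Pairing the modes $n$ and $-n$ gives
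\begin{align*}
\EE|\Xi|^2&=2\sum_n\jp n^{-2}\big|\chi(n/L)e^{in(x-y)-ir\jp n^2}-c\big|^2\\
&\ge4\sum_{1\le n\le L}\jp n^{-2}\sin^2(n(x-y))\gtrsim d.
\end{align*}
For the last inequality we kept the terms with $n\le\max(1,1/\dist(x-y,\pi\ZZ))$, which is possible because $d\ge1/L$. Apply this decomposition to $\phi'$ in the formula for $Q_\tau$, and condition on $\phi'(y)$. Then \eqref{eq:heat} produces a factor $e^{-ck^2\tau d}=e^{-ck^\eps}$. Hence $Q_\tau G_l''$ is negligible.

The field defining $G_l'$ is admissible. By Lemma \ref{lem:fixed} it is $\prec\alpha(r)$, where
\[
\alpha(r)^2=k^2l^{2-2\beta}\sum_n\frac{l^2}{l^4+n^2}\Big|\sum_m\chi(m/L)e^{-irm^2}\,\widehat{1_E}(n-m)\Big|^2.
\]
The weights $l^2/(l^4+n^2)$ have bounded sum and are at most $l^{-2}$. Also $\|1_E\|_2^2\lesssim d$. So \eqref{eq:mv} gives
\[
\int_0^T\alpha(r)^2\dd r\lesssim k^2l^{2-2\beta}d\,(T+l^{-2}\log L)\lesssim k^2l^{-2\beta}d\log k.
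\]
By Proposition \ref{prop:static}, $G_l'\prec k^{-1}l^{-\beta}d^{1/2}$. The same bound therefore holds for $Q_\tau G_l$. Finally, $\int_0^1\tau^{-1/2}d^{1/2}\dd\tau\lesssim k^{-1+\eps}$. This completes the proof of Theorem \ref{thm:avg}.
\end{proof}

\begin{cor}\label{cor:young}
Let $y$ be a dominated solution with potential $V_{\le K}$ on an interval $J\subset[0,1]$, and let $N=K^{150}$. For all $p<\infty$ and $k\le K$,
\[
\big\|[X^1[\nabla b_k(y)]]_{\theta;J}\big\|_{L^p}\lesssim k^{-\sigma/2},\qquad
\big\|[X^{2,N}[\nabla^2b_{\le K}(y)]]_{\theta;J}\big\|_{L^p}\lesssim K^{2-\sigma/2}.
\]
\end{cor}

\begin{proof}
Interpolate \eqref{eq:avg2} with the bound $\|Y_{s,t}\|\lesssim|t-s|^{3/4}$ from \eqref{eq:triv}, giving weight $8\eta$ to the latter. We obtain $Y_{s,t}\prec k^{-\rho+16\eta}|t-s|^{1/2+2\eta}$. By Kolmogorov's theorem, $[Y]_{\theta;J}$ is $O(k^{-\rho+\sigma/2})$ in $L^p$. Multiplication by $k^{2-\beta}$ proves the first estimate. In the same way, a block with $K^{1/2}\le k\le K$ contributes $O(k^{2-\sigma/2})$ to the second. By \eqref{eq:triv}, the blocks with $k<K^{1/2}$ contribute $O(K^{3/2})$ in total.
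\end{proof}

\section{Schr\"odinger equation with a H\"older potential}\label{sec:main}

\subsection{Approximation of dominated solutions}

Both main theorems follow from one approximation statement.

\begin{prop}\label{prop:approx}
Let $u$ be a dominated solution with potential $V$. Let $u^K$ solve \eqref{eq:snls} with potential $V_{\le K}$, and with the same initial value and noise. Then
\[
\mathbb P\Big(\sup_{t\le1}\|u_t-u_t^K\|>K^{-\beta/4}\Big)\longrightarrow0\qquad(K\to\infty).
\]
The convergence is uniform when $\|V\|_{C^\beta}$ and the domination constant stay bounded.
\end{prop}

\begin{proof}
We use the classical telescoping argument for one-step approximations. Put $t_j=jK^{-2}$ and $J_j=[t_j,1]$ for $0\le j\le K^2$. Put also
\[
\delta=K^{-2-\beta/2},\qquad K_0=K^{\beta/30},\qquad N=K^{150}.
\]
Let $y^j$ solve \eqref{eq:snls} on $J_j$ with potential $V_{\le K}$ and $y^j_{t_j}=u_{t_j}$. These solutions are dominated, uniformly in $j$ and $K$, and $y^0=u^K$.

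\emph{Step 1: the local error.} The process $v_t=S(-t)(u_t-y^j_t)$ satisfies
\[
v_t=-\gamma\int_{t_j}^tv_r\dd r-\Gamma\int_{t_j}^tS(-r)\big(b_{\le K}(u_r)-b_{\le K}(y^j_r)\big)\dd r-\Gamma\sum_{k>K}X^0_{t_j,t}[b_k(u)].
\]
For $|t-s|\le K^{-2}$, estimate \eqref{eq:avg1} bounds the $L^p$ norm of $\sum_{k>K}X^0_{s,t}[b_k(u)]$ by $CK^{-1-3\beta/4}|t-s|^{1/2}$. The Lipschitz constant of $b_{\le K}$ is $O(K^2)$. Kolmogorov's theorem and Gronwall's lemma therefore give
\[
\Big\|\sup_{[t_j,t_{j+1}]}\|u-y^j\|\Big\|_{L^p}\lesssim K^{-2-3\beta/4}.
\]

\emph{Step 2: the good event.} Consider the following conditions, for all $j<K^2$:
\begin{gather*}
\sup_{[t_j,t_{j+1}]}\|u-y^j\|\le\delta,\qquad\|y^j\|_{L^4(J_j;C^{2/5})}\le K,\\
\sum_{K_0<k\le K}\big[X^1[\nabla b_k(y^j)]\big]_{\theta;J_j}\le1,\qquad
\big[X^{2,N}[\nabla^2b_{\le K}(y^j)]\big]_{\theta;J_j}\le K^2.
\end{gather*}
By Step 1, domination and Corollary \ref{cor:young}, each left side is smaller in every $L^p$ than its right side by a fixed power of $K$. There are $O(K^2)$ conditions, so all of them hold with probability $1-O(K^{-1})$. Fix $Z\ge1$, and require in addition that
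\[
\sum_{k\le K_0}\big[X^1[\nabla b_k(y^0)]\big]_{\theta;J_0}\le Z.
\]
By Corollary \ref{cor:young}, this fails with probability $O(1/Z)$.

\emph{Step 3: summing the errors.} We work on the good event. Let $\Lambda=\Lambda(Z+2)$ be given by Proposition \ref{prop:stab}, and take $K$ so large that $(\Lambda+1)K^{-\beta/2}\le K^{-\beta/4}$. We claim that
\begin{equation}\label{eq:ind}
\sup_{J_j}\|y^j-y^0\|\le j\Lambda\delta\qquad(0\le j<K^2).
\end{equation}
This is trivial for $j=0$. Suppose it holds for some $j$ with $j+1<K^2$. Then $\|y^j-y^0\|\le K^{-\beta/4}$ on $J_j$. The field $a=\sum_{k\le K_0}(\nabla b_k(y^j)-\nabla b_k(y^0))$ satisfies $|a|\lesssim K_0^3|y^j-y^0|^{1/2}$. Hence
\[
\|a\|_{L^\infty_tL^4_x}\lesssim K^{\beta/10-\beta/8}.
\]
For large $K$, \eqref{eq:triv} gives $[X^1[a]]_{\theta;J_j}\le1$, and so $[X^1[\nabla b_{\le K}(y^j)]]_{\theta;J_j}\le Z+2$. At time $t_{j+1}$ the solutions $y^j$ and $y^{j+1}$ differ by at most $\delta$. By Proposition \ref{prop:stab} they differ by at most $\Lambda\delta$ on $J_{j+1}$. This proves \eqref{eq:ind}.

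On $[t_j,t_{j+1}]$ we now have $\|u-y^0\|\le\delta+K^2\Lambda\delta\le K^{-\beta/4}$. The probability in the statement is therefore $O(1/Z+1/K)$ for $K$ large in terms of $Z$. Let $K\to\infty$ and then $Z\to\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:noise} and \ref{thm:det}}

Let $u^K$ be the solution with potential $V_{\le K}$ and initial value $u_0$. These solutions are dominated uniformly in $K$.

\emph{Uniqueness.} By Proposition \ref{prop:approx}, every dominated solution is the limit in probability of $u^K$.

\emph{Existence.} For $K'\ge2K$ we have $(V_{\le K'})_{\le K}=V_{\le K}$. Apply Proposition \ref{prop:approx} to the solution $u^{K'}$ and the potential $V_{\le K'}$. By its uniformity, $(u^K)$ is Cauchy in probability in $C([0,1];H)$. The limit $u$ is adapted to $u_0$ and $W$, and it inherits the bound $\Law(u_t)\le C\mu$. For $k\le K$ write
\[
b_{\le K}(u^K)-\bb(u)=(b_{\le K}-b_{\le k})(u^K)+\big(b_{\le k}(u^K)-b_{\le k}(u)\big)+(b_{\le k}-\bb)(u).
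\]
In $L^1(\Omega\times[0,1];H^{-1})$, the outer terms are $O(k^{-\beta})$ by \eqref{eq:bdef}. The middle term tends to zero for fixed $k$. Hence $u$ solves the equation.

\emph{Invariance.} We have $\nu_{V_{\le K}}\to\nu_V$ in total variation. If $u_0$ has law $\nu_V$, then the invariance of $\nu_{V_{\le K}}$ gives $\Law(u_t^K)\to\nu_V$. So $u_t$ has law $\nu_V$.

\emph{Stability.} The solutions with potentials $V^n$ have a common domination constant, so Proposition \ref{prop:approx} holds uniformly in $n$. For fixed $K$ we have $V^n_{\le K}\to V_{\le K}$ in $C_b^2$, and the corresponding solutions converge by Gronwall's lemma. This proves the third assertion.

Finally, let $\gamma=0$ and take $u_0$ with law $\nu_V$. The solution is a measurable function of $u_0$, which defines $\Phi$. The processes $t\mapsto\Phi_{t+s}(u_0)$ and $t\mapsto\Phi_t(\Phi_s(u_0))$ are dominated solutions with the same initial value. They therefore agree almost surely. \qed

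\section{Open problems and concluding remarks}\label{sec:open}

For $\gamma>0$, Theorem \ref{thm:avg} bounds the $k$-th block of the linearized drift by $k^{-\beta+\eps}$. We expect this order to be correct, and hence $\beta=0$ to be the threshold for pathwise uniqueness. No counterexample for $\beta<0$ is proved here.

The exponent $2/3$ in Theorem \ref{thm:det} is probably not optimal. It arises because Section \ref{sec:forward} follows the linear flow only for time $k^{-2+\beta}$. Estimate \eqref{eq:avg1} holds for all $\beta>0$ without noise. A proof of \eqref{eq:avg2} with $\rho=2$ for the Hamiltonian flow would therefore extend Theorem \ref{thm:det} to all H\"older potentials.

Our argument uses the Gibbs measure to control one-time laws. This is why the nonlinearity is a gradient and the initial value is random. It remains open whether the noise alone regularizes \eqref{eq:snls} for a distributional nonlinearity and a prescribed initial value. It is also open whether uniqueness holds path by path, as it does for the equations in \cite{BHR}.

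\begin{thebibliography}{99}
\bibitem{AF} L. Ambrosio, A. Figalli, \emph{On flows associated to Sobolev vector fields in Wiener spaces: an approach \`a la DiPerna--Lions}, J. Funct. Anal. 256 (2009).
\bibitem{AFS} Z. Ammari, S. Farhat, V. Sohinger, \emph{Almost sure existence of global solutions for general initial value problems}, arXiv:2305.17789.
\bibitem{ABLM} S. Athreya, O. Butkovsky, K. L\^e, L. Mytnik, \emph{Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BHR} F. Bechtold, F. A. Harang, N. Rana, \emph{Non-linear Young equations in the plane and pathwise regularization by noise for the stochastic wave equation}, arXiv preprint, 2022.
\bibitem{Bo} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).
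\bibitem{BGS} O. Butkovsky, I. Gasteratos, M. Salins, \emph{Stochastic wave equations with irregular coefficients: well-posedness and Smoluchowski--Kramers approximation with explicit rate}, arXiv:2612.47512.
\bibitem{CFL} E. A. Carlen, J. Fr\"ohlich, J. Lebowitz, \emph{Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise}, arXiv:1409.2327.
\bibitem{CG} R. Catellier, M. Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).
\bibitem{ChG} K. Chouk, M. Gubinelli, \emph{Nonlinear PDEs with modulated dispersion I: Nonlinear Schr\"odinger equations}, arXiv:1303.0822.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{GPRY} P. T. Gressman, L. B. Pierce, J. Roos, P.-L. Yung, \emph{A new type of superorthogonality}, arXiv:2212.08956.
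\bibitem{GJ} M. Gubinelli, M. Jara, \emph{Regularization by noise and stochastic Burgers equations}, Stoch. Partial Differ. Equ. Anal. Comput. 1 (2013).
\bibitem{GP} I. Gy\"ongy, \'E. Pardoux, \emph{On the regularization effect of space-time white noise on quasi-linear parabolic partial differential equations}, Probab. Theory Related Fields 97 (1993).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).
\bibitem{Luo} Y. Luo, \emph{Almost sure local well-posedness for the nonlinear Schr\"odinger equations on $\TT^d$ with non-algebraic nonlinearity}, arXiv:2608.04643.
\bibitem{LZ} T. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem{MP} F. Masiero, E. Priola, \emph{Well-posedness of semilinear stochastic wave equations with H\"older continuous coefficients}, J. Differential Equations 263 (2017).
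\bibitem{OOP} T. Oh, M. Okamoto, O. Pocovnicu, \emph{On the probabilistic well-posedness of the nonlinear Schr\"odinger equations with non-algebraic nonlinearities}, arXiv:1708.01568.
\bibitem{Pi} G. Pisier, \emph{An inequality for $p$-orthogonal sums in non-commutative $L_p$}, Illinois J. Math. 44 (2000).
\bibitem{PX} G. Pisier, Q. Xu, \emph{Non-commutative martingale inequalities}, Comm. Math. Phys. 189 (1997).
\bibitem{TJ} N. Tomczak-Jaegermann, \emph{The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$}, Studia Math. 50 (1974).
\bibitem{Ve} A. Yu. Veretennikov, \emph{On strong solutions and explicit formulas for solutions of stochastic integral equations}, Math. USSR Sb. 39 (1981).
\bibitem{Zv} A. K. Zvonkin, \emph{A transformation of the phase space of a diffusion process that removes the drift}, Math. USSR Sb. 22 (1974).
\bibitem{Zy} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).
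\end{thebibliography}

\end{document}
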